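# Symplectic rational connectedness is not a birational invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that symplectic rational connectedness is invariant under symplectic birational cobordism, in every even real dimension at least 8. We also show that the fundamental groups of symplectically rationally connected manifolds are exactly the finite groups. In the positive direction, we prove that a smooth projective variety is rationally connected if and only if it is stably birational to a symplectically rationally connected one.

## 1. Introduction

Following Hu and Ruan [HR], a closed symplectic manifold is *$k$-point rationally connected* if it has a nonzero genus zero descendant Gromov–Witten invariant, in a nonzero curve class, with $k$ point insertions. It is *strongly* so if the invariant can be taken primary. For $k=2$ we say *symplectically rationally connected*, or SRC.

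The case $k=1$ is symplectic uniruledness. For projective manifolds it agrees with uniruledness, by Kollár [Ko2] and Ruan [Ru]. Hu, Li and Ruan [HLR] proved that it is invariant under birational cobordism, and in particular under symplectic blow-up and blow-down. Chen, Du and Hu [CDH] extended this to orbifolds. The next problem in this programme is the following [LR, HR].

**Conjecture.** *Symplectic rational connectedness is invariant under symplectic birational cobordism.*

Chen, Du and Wang [CDW] give this conjecture as motivation for their reconstruction of the Gromov–Witten theory of weighted blowups. It is known in real dimension 4 (see [LR]). It is also known for blow-ups of points and of certain centres with convex normal bundle [Hu, La, HR]. Recent comparison formulas likewise assume positivity [LY].

**Theorem A.** *Let $B$ be a Barlow surface with ample canonical class, and let $r\ge2$. For a suitable product Kähler form, $X=B\times\mathbb P^r$ contains a symplectic submanifold $Z\cong\mathbb{CP}^2\#30\overline{\mathbb{CP}}{}^2$ whose blow-up $M$ has the following properties.*

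1. *The point class is not nilpotent in the small quantum cohomology of $M$.*
2. *$M$ is strongly SRC and is $k$-point rationally connected for all $k$. The blow-up $M\times\mathbb P^1$ of $X\times\mathbb P^1$ is strongly $k$-point rationally connected for all $k$.*

*All genus zero invariants of $X$ and of $X\times\mathbb P^1$ with two point insertions vanish.*

Thus the conjecture fails in every even real dimension at least 8. Its $k$-point variants fail for all $k\ge 2$, with or without descendants. Real dimension 6 remains open.

Rationally connected projective manifolds are simply connected. The symplectic situation is different.

**Theorem B.** *A group is the fundamental group of a closed SRC manifold if and only if it is finite. Every finite group occurs for a strongly SRC blow-up of $B\times\mathbb P^4$, where $B$ is a threefold of general type.*

It is a longstanding question whether every rationally connected projective manifold is SRC. This would imply Kollár's conjecture that rational connectedness is a symplectic deformation invariant. Kollár's conjecture is known in dimension three [Vo, Ti], for homogeneous spaces and their low degree complete intersections [St], and for toric varieties [Ta]. Tian [Ti] also showed that many rationally connected threefolds are birational to SRC varieties. We prove a stable form of this for all rationally connected varieties.

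**Theorem C.** *A smooth complex projective variety is rationally connected if and only if it is stably birational to a smooth projective strongly SRC variety.*

Consequently, SRC is a stable birational invariant of projective manifolds if and only if every rationally connected projective manifold is SRC. We do not decide whether these equivalent statements hold.

**The idea.** Gromov's h-principle embeds a rational surface $Z$ in $B\times\mathbb P^r$ so that $Z\to B$ has nonzero degree, which is impossible holomorphically. Two general points are then joined by a line, a rational curve in $Z$, and another line. Such chains are obstructed and contribute nothing in $X$. In the blow-up, the middle curve can wind around the fibres of the exceptional divisor. Its contribution is then governed by a power of a Seidel element and is nonzero.

This was suggested by the principle that the quantum cohomology of a blow-up contains copies of that of the centre (Bayer [Bay], McDuff [Mc], Iritani [Ir]). Our proofs use neither those results nor a degeneration formula.

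## 2. Conventions

Dimensions are complex unless stated otherwise, and all stable maps have genus zero. We identify rational homology and cohomology by Poincaré duality. A class is *carried by* a closed set if it comes from the homology of every neighbourhood of that set. We use the following standard properties of Gromov–Witten invariants [FO, Ru, LT, Si].

**(G1)** They are deformation invariant, can be computed with any tame $J$, and satisfy the Kontsevich–Manin axioms. In particular, $\int\gamma_0*\dots*\gamma_k$ is the generating series of *fixed-domain* invariants. These count stable maps whose stabilized domain is a given $(\mathbb P^1;z_0,\dots,z_k)$. Such a map has a main component with trees attached, each tree containing at most one marking.

**(G2)** They are local. If the insertions are carried by closed sets, only stable maps whose markings lie in those sets contribute. The invariant depends only on $J$ near the images of these maps, and is their signed count when they are simple, isolated and transverse. The class defined by leaving one insertion free is carried by the set of values of that marking.

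**(G3)** For projective manifolds they agree with the algebraic invariants.

**Lemma 2.1.** *Suppose $\mathrm{pt}^{*k}\ne0$ in the quantum cohomology of $M$, where $k\geq2$. Then $M$ is strongly SRC and $k$-point rationally connected, and $M\times\mathbb P^1$ is strongly $k$-point rationally connected.*

*Proof.* Since $\mathrm{pt}*\mathrm{pt}\ne0$, some $\langle \mathrm{pt},\mathrm{pt},\gamma\rangle_\beta$ with $\beta\neq 0$ is nonzero. Also, some fixed-domain invariant with insertions $\gamma$ and $k$ points is nonzero. This is the ancestor invariant with $\bar\psi_0^{k-2}$ at the marking carrying $\gamma$. By [KM] it is a linear combination of descendant invariants with the same $k$ point insertions. By taking graphs, it is also the primary invariant of $M\times\mathbb P^1$, of degree one over $\mathbb P^1$, with insertions $\gamma\times\mathrm{pt}$ and $k$ points. ∎

## 3. Blow-ups with negative centre

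Let $(X,\omega)$ be a closed symplectic manifold of dimension $n$. Let $Z\subset X$ be a connected symplectic submanifold of codimension $r\ge2$, which is itself a projective manifold with Kähler form $\omega|_Z$. Write $\mathcal N$ for its normal bundle, $\pi:M\to X$ for the blow-up, and $\iota:E\to M$ for the exceptional divisor. Let $p:E\to Z$ be the projection and put $\zeta=-\iota^*E$.

We assume given a symplectic hypersurface $D$ disjoint from $Z$, a class $w\in H^2(X;\mathbb Z)$, and a tame $J_0$ making $D$ and $Z$ holomorphic, such that:

* **(H1)** $[\omega]=w+\frac12D$ and $c_1(X)=\lambda D-\kappa w$, where $\kappa>0$ and $\kappa\ge\dim Z-1$.
* **(H2)** Every $J_0$-sphere in $D$ has nonnegative intersection number with $D$.

The degrees of a curve class against $D$, $w$ and $E$ are written $a$, $w$ and $e$. Its Chern number in $M$ is
$$\lambda a-\kappa w-(r-1)e .$$

### Almost complex structures

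Call a tame $J$ on $X$ *adapted* if it induces the given complex structure on $Z$ and agrees to infinite order along $Z$ with one of the following:

* an integrable structure, or
* the linear structure defined on a tubular neighbourhood by a connection on $\mathcal N$.

An adapted $J$ lifts smoothly to $M$. The lift is tamed by the forms of sufficiently small blow-ups, and makes $\pi$ and $p$ holomorphic.

For a closed set $K\supset Z$, we say $J$ is *generic off $K$* if it is generic among structures with a prescribed infinite jet along $K$. The transversality results of [MS, Chapters 3 and 6] then apply to simple spheres not contained in $\pi^{-1}K$, to trees of distinct such spheres, and to their evaluation maps. This includes evaluation at points lying over $K$: a cokernel element of the constrained universal problem vanishes on an open set, and hence everywhere.

**Lemma 3.1.** *Fix $x\in X\setminus K$, and let $J$ be adapted and generic off $K$.*

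*(a) A simple sphere in $M$ with $a=0$ that is not contained in $\pi^{-1}K$ is disjoint from $E$.*

*(b) Suppose $\ell$ distinct simple spheres, none contained in $\pi^{-1}K$, have connected union containing $x$. Then their total class satisfies*
$$\lambda a-\kappa w-(r-1)e\ge \ell+1 .$$

*Proof.* (a) The sphere has nonconstant image in $X$, so $w\ge1$. If it meets $E$, then $e\ge1$ by positivity of intersections. Its moduli space then has dimension at most $n-3-\kappa-(r-1)=\dim Z-2-\kappa<0$.

(b) Simple stable maps through $x$ with at least $\ell-1$ nodes form a space of dimension at most $c_1-2-(\ell-1)$, where $c_1$ is their Chern number. ∎

### The quantum product

If $J=J_0$ along $D$, every sphere has $a\ge0$, by (H2) and positivity of intersections. Positivity of area gives $w\geq -a/2$. We weight a class by $S^aT^wq^{-e}$. By Gromov compactness and the dimension axiom, this defines the quantum product $*$ of $M$ over $\mathbb Q[q^{\pm1}]((T))[[S]]$.

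Let $\circ$ be its reduction modulo $S$. This is an associative product over $\mathbb Q[q^{\pm1}][[T]]$. We only multiply even classes, which commute.

**Lemma 3.2.** *For $c\in H^*(M)$,*
$$E\circ c\equiv E\cup c-q\,\iota_*p^*p_*\iota^*c \pmod T .$$

*Proof.* Nonconstant stable maps with $a=w=0$ lie in fibres of $p$. In fibre degree $j$, the two-pointed moduli space has virtual dimension $n-1+j(r-1)$. It evaluates into $E\times_ZE$, which has dimension $n-1+(r-1)$. So only $j=1$ contributes. Lines in fibres are regular, have $e=-1$, and evaluate with degree one onto $E\times_ZE$. ∎

For $\gamma\in H^*(Z)$ put
$$\Phi(\gamma)=\iota_*\big((\zeta^{r-1}-q)\,p^*\gamma\big).$$
By the lemma, $E\circ c\equiv\Phi(\gamma)$ modulo $T$ whenever $\iota^*c=\zeta^{r-1}p^*\gamma$.

**Lemma 3.3.** *Let $J$ be adapted, $x\notin Z$, and $V\subset Z$ a complex submanifold. Let $u$ be a simple sphere in $X$ through $x$ and $V$, whose proper transform $\tilde u$ has $e=1$. Then $u$ is an isolated transverse solution of the incidence problem $(x,V)$ if and only if $\tilde u$ is one for $(x,p^{-1}V)$, and their signs agree.*

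*Proof.* Let $z$ be the point mapped to $Z$. Since $e=1$, the curve $u$ is not tangent to $Z$ at $z$. The complex linear map $d\pi:\tilde u^*TM\to u^*TX$ is an isomorphism away from $z$. At $z$ its image is $TZ+\operatorname{im}du$, and it vanishes to first order in the remaining directions.

This map intertwines the linearized Cauchy–Riemann operators. It therefore also intertwines the linear homotopies to their complex linear parts. By removal of singularities, it identifies solutions tangent to $p^{-1}V$ at $z$ with solutions tangent to $V$ at $z$. The kernels and cokernels of the constrained problems are thus identified throughout the homotopy that defines the sign. ∎

## 4. Curves in the centre contribute to the blow-up

Fix $k\ge2$, distinct points $z_0,\dots,z_k\in\mathbb P^1$, smooth closed subvarieties $Z_1,\dots,Z_k\subset Z$, and $w_0>0$. Call a fixed-domain stable map to $Z$ *interpolating* if it has degree $w=w_0$ and sends the $i$-th marking into $Z_i$ for $1\le i\le k$.

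**Proposition 4.1.** *Suppose that:*

* *the set of interpolating maps is finite and nonempty;*
* *each is a free morphism $u:\mathbb P^1\to Z$ at which the evaluation map $\operatorname{Hom}(\mathbb P^1,Z)\to Z^k$ is transverse to $\prod Z_i$;*
* *they have the same Chern number in $Z$, and their images are pairwise equal or disjoint.*

*Then the coefficient of $T^{w_0}$ in $\Phi[Z_1]\circ\dots\circ\Phi[Z_k]$ is nonzero.*

*Proof.* We pair this coefficient with a cup power $E^i$, $i\ge0$, and compute the resulting fixed-domain invariant.

**Step 1: an algebraic model.** The class $c_1(\mathcal N)=-\kappa w-c_1(Z)$ has type $(1,1)$. It is therefore $c_1(\mathcal L)$ for an algebraic line bundle $\mathcal L$. On each interpolating map, $\mathcal L$ has the same degree $-b<0$.

Let $U$ be a regular neighbourhood of the union of their images. It has the homotopy type of a 2-complex, so $\mathcal N\cong\mathcal L\oplus\mathcal O^{r-1}$ smoothly over $U$. Every irreducible compact curve in $U$ is homologous to a positive multiple of one of the images, so $\mathcal L$ has negative degree on it.

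Choose a connection on $\mathcal N$ that induces this holomorphic structure near the closure of a smaller neighbourhood $U'\Subset U$. Choose an adapted $J$ that equals $J_0$ along $D$ and equals the resulting linear structure on a thin closed disc bundle $O$ over $\overline{U'}$. Take it generic off $Z\cup D\cup O$.

A simple sphere contained in $O$ but not in $Z$ gives a nonzero section of a sum of line bundles of nonpositive degree. Such a section has no zeros. Together with Lemma 3.1(a), this shows that every sphere with $a=0$ is contained in $E$ or disjoint from it.

The stable maps contributing to our invariant therefore lie in $E$, over interpolating maps. Now let $P$ be the blow-up of the bundle of lines $\mathbb P(\mathcal L\oplus\mathcal O^{r-1}\oplus\mathcal O)\to Z$ along the section given by the last summand. Let $D$ be its divisor at infinity. The contributing maps to $P$ with $a=0$ and $w=w_0$ have the same description, and their images have isomorphic neighbourhoods. By (G2) and (G3), we may compute algebraically on $P$.

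**Step 2: reduction to sections.** Let $F$ be the blow-up of $\mathbb P^r$ at a point. For each interpolating $u$, the pullback $u^*P$ is the $F$-bundle $\mathcal F_b\to\mathbb P^1$ obtained by blowing up $\mathbb P(\mathcal O(-b)\oplus\mathcal O^r)$ along the last section.

Near $u$, the fixed-domain moduli space of $Z$ is the smooth variety $\operatorname{Hom}(\mathbb P^1,Z)$. The moduli space of $P$ over it is the family of spaces of stable sections of the pulled-back bundles. The conditions $Z_i$ cut out $u$ transversally. By base change for virtual classes, each $u$ contributes the count of sections of $\mathcal F_b$ with $a=0$ and the following insertions in fixed fibres: one $E^i$, and $k$ copies of
$$E\big((-E)^{r-1}-q\big)=\mathrm{pt}-qE\in H^*(F)[q].$$

**Step 3: the count.** The manifold $F$ is Fano. The bundle $\mathcal F_b$ is the fibre sum of $b$ copies of $\mathcal F_1$, compatibly with the divisors $D$ and $E$. By the gluing formula for sections ([Se], [MS, §11.4]), the count is
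$$\int_F\sigma^{\circ b}\circ(\mathrm{pt}-qE)^{\circ k}\cup E^i .$$
Here $\sigma$ is the Seidel element modulo $S$. It is obtained by evaluating sections of $\mathcal F_1$ with $a=0$ in one fibre, with weight $q^{-e}$.

On $\mathcal F_1$ the divisor $D$ is nef. An irreducible curve with $a=0$ either lies in $E$ and has $e\le0$, or is a constant section disjoint from $E$. Stable sections with $a=0$ have virtual dimension $(r-1)(1-e)$. If $e<0$, they evaluate into $E\cap F\cong\mathbb P^{r-1}$ and so contribute zero. If $e=0$, they are the constant sections through the proper transform of a hyperplane containing the blown-up point. These have normal bundle $\mathcal O(-1)\oplus\mathcal O^{r-1}$ and are regular. Hence $\sigma=D-E$.

In $F$, nonconstant curves with $a=0$ lie in $E$. Thus $D\circ E=\mathrm{pt}\circ E=\mathrm{pt}\circ\mathrm{pt}=0$, and the count equals
$$(-1)^{b+k}q^k\int_F E^{\circ(b+k)}\cup E^i .$$
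The proof of Lemma 3.2 applies to $F$ and gives
$$E^{\circ r}=E^r+(-1)^rqE,\qquad E^{\circ(r+1)}=(-1)^rq\,E^{\circ2},\qquad E^{\circ 2}\neq0 .$$
So $E^{\circ(b+k)}$ is a nonzero combination of $E,\dots,E^r$, and the count is nonzero for some $i$. Every interpolating map contributes this same amount. ∎

## 5. A non-nilpotence criterion

Let $Y$ be the blow-up of $\mathbb P^m$, $m\ge2$, along a smooth subvariety $\Gamma$ of pure codimension two. Let $H$ be the hyperplane class and $E_Y$ the exceptional divisor. Fix an integer $t\ge m^2$ such that $L=tH-E_Y$ is ample.

**Theorem 5.1.** *Let $B$ be a projective $m$-fold with an integral ample class $w$ such that $c_1(B)=-\kappa w$ and $\kappa\ge m-1$. Suppose a continuous map $f:Y\to B$ satisfies $f^*w=\nu L$ for an integer $\nu>0$. Assume that either*

* *$r>m$, or*
* *$r=m$, $B$ is simply connected, and $c_m(f^*TB-TY)=0$.*

*Then $X=B\times\mathbb P^r$ contains a symplectic copy $Z$ of $Y$ such that the point class is not nilpotent in the quantum cohomology of the blow-up $M$.*

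*Proof.* Note that $\delta=\deg f$ is positive, because $f^*w^m=\nu^mL^m$.

**Step 1: the embedding.** Let $D=B\times\mathbb P^{r-1}$. Give $X$ a product Kähler form in the class $w+\frac12D$, and give $Y$ a Kähler form in the class $\nu L$. Put $W=X\setminus D=B\times\mathbb C^r$.

We use Gromov's theorem ([Gr, §3.4.2], [EM, Theorem 12.1.1]). Consider a smooth embedding of a closed symplectic manifold in real codimension at least four. Suppose it preserves the symplectic cohomology class, and its differential is homotopic through monomorphisms to a symplectic one. Then it is isotopic to an embedding that preserves the symplectic form.

The Stiefel manifold of $m$-frames in $\mathbb C^{m+r}$ is $2r$-connected. So there is a unitary monomorphism $TY\to f^*TB\oplus\mathbb C^r$. By the Smale–Hirsch theorem, it is homotopic to the differential of an immersion $Y\to W$ homotopic to $(f,0)$.

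If $r>m$, a generic such immersion is an embedding. If $r=m$, its normal Euler number is $c_m(f^*TB-TY)=0$, and its homological self-intersection in $B\times\mathbb C^r$ is zero. Its signed number of double points is therefore zero. The Whitney trick removes them by a regular homotopy in the simply connected manifold $W$.

Gromov's theorem now gives $Z\subset W$, which we identify with $Y$.

**Step 2: rational curves in $Y$.** Put
$$\mu=\nu(t-m+1),\qquad \theta=\frac{\nu tm}{m+1}.$$
Since $t\ge m^2$, we have $\mu>\theta$.

A rational curve $C$ through a very general point of $Y$ is free [Ko1, II.3], so $-K_Y\cdot C\ge2$. Also $H\cdot C\ge1$. From $L=-K_Y+(t-m-1)H$ we get
$$w(C)\ge\mu. \tag{1}$$

Let $k=(m+1)s+1$ with $s\geq 1$, and let $y_1,\dots,y_k\in Y$ be very general. We verify the hypotheses of Proposition 4.1 for $Z_i=\{y_i\}$ and $w_0=\theta(k-1)$.

Suppose a morphism $v:\mathbb P^1\to Y$ satisfies $v(z_i)=y_i$ for $j\ge1$ of the indices. By generic smoothness, $H^0(v^*TY)$ surjects onto the sum of the $j$ fibres. Hence $-K_Y\cdot v\ge m(j-1)$. Since
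$$L=\tfrac{t}{m+1}(-K_Y)+\big(\tfrac t{m+1}-1\big)E_Y,$$
we get $w(v)\ge\theta(j-1)$, with equality only if $E_Y\cdot v=0$.

Consider an interpolating map, and suppose $j$ of the $k$ constrained markings lie on its main component. By (1), its degree is at least $\theta(j-1)+\mu(k-j)$. This forces $j=k$ and leaves no room for trees. The map is therefore the lift of a degree $ms$ map to $\mathbb P^m$ that misses $\Gamma$.

There is exactly one such map, by the following standard count. A tuple of $m+1$ binary forms of degree $ms$ has $mk+1$ coefficients, and interpolation imposes $mk$ linear conditions. Suppose a nonzero solution has a common factor of degree $j$. Removing it and applying the preceding bound in $\mathbb P^m$ gives $(m+1)(ms-j)\ge m(k-j-1)$, so $j=0$. In particular no nonzero solution vanishes at $z_1$, and the solution is unique up to scale.

Evaluation on degree $ms$ maps is thus birational onto $(\mathbb P^m)^k$. The solution is therefore a general map of degree $ms$, so it misses $\Gamma$. It is free and transversally cut out. Writing $\Phi=\Phi(\mathrm{pt}_Y)$, Proposition 4.1 gives:
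$$\text{the coefficient of }T^{\theta(k-1)}\text{ in }\Phi^{\circ k}\text{ is nonzero for arbitrarily large }k. \tag{2}$$

**Step 3: curves from a point to $E$.** A generic tame $J_B$ on $B$ has no spheres, because their expected dimension is at most $m-3-\kappa<0$. Choose $J_0$ to be the product of $J_B$ and the standard structure near $D$. Then (H1) and (H2) hold with $\lambda=r+1$, and every sphere in $D$ has $a\ge1$.

Fix $x\notin Z\cup D$. Let $J$ be adapted, equal to $J_0$ along $D$, and generic off $Z\cup D$. By Lemma 3.1(a), stable maps with $a=0$ that meet $E$ lie in $E$. In particular $\mathrm{pt}\circ E=0$.

Consider a stable map with $a=1$ that passes through $x$ and meets $E$. It has no nonconstant component in $D$, since some other component would then meet $D$ and give $a\ge2$. Take the simple spheres underlying its components outside $E$, and the connected component of their union that contains $x$. This meets $E$, so its class has $e\geq1$. Lemma 3.1(b) excludes $a=0$ for this class. So it has $a=1$, and $w\ge0$ by positivity of area. The inequality
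$$r+1-\kappa w-(r-1)e\ge\ell+1$$
now forces $(w,e,\ell)=(0,1,1)$.

Call such a sphere a *leg*, and call its intersection with $E$ its *foot*. All other components have $a=0$. Those outside $E$ would miss both $E$ and the leg, so by connectedness there are none. The stable map is thus a leg with a possibly empty curve in $E$ attached at its foot.

The legs form a compact zero-dimensional space, so there are finitely many. By transversality their feet lie over very general points of $Y$. Let $c$ be the signed sum of their homology classes.

In $X$, classes with $(a,w)=(1,0)$ have the least possible positive area. All their stable maps are therefore simple spheres, and those through $x$ and $Z$ are exactly the images of the legs. By Lemma 3.3,
$$E\cdot c=\sum_{(a,w)=(1,0)}\langle\mathrm{pt},[Z]\rangle^X_\beta .$$
For the product almost complex structure, the curves counted on the right are lines in the copy of $\mathbb P^r$ through $x$. This copy has intersection number $\delta$ with $Z$. So $E\cdot c=\delta$, that is, $\iota^*c=\delta\,\zeta^{r-1}p^*\mathrm{pt}_Y$.

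**Step 4: conclusion.** Let $\xi$ be the coefficient of $S$ in $\mathrm{pt}*E$. By (1), a curve in $E$ through a foot either lies in a fibre of $p$ or has $w\ge\mu$.

A leg with a fibre curve of degree $j\ge1$ contributes a class of dimension $1+j(r-1)$. This class is carried by finitely many legs and fibres, so it vanishes. Hence $\xi=q^{-1}c+O(T^\mu)$.

By (1) and Lemma 3.2, we also have $E\circ c=\delta\Phi+O(T^\mu)$. The coefficient of $S$ in $\mathrm{pt}*E*E$ is therefore
$$\eta=\xi\circ E=q^{-1}\delta\,\Phi+O(T^\mu).$$

Suppose $\mathrm{pt}^{*j}=0$. The coefficient of $S^j$ in $(\mathrm{pt}*E*E)^{*j}$ then gives $\eta^{\circ j}=0$. By the binomial theorem, $\Phi^{\circ k}$ is divisible by $T^{\mu(k-j+1)}$ for all $k\ge j$. Since $\mu>\theta$, this contradicts (2). ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Barlow's surface [Ba] has deformations $B$ with ample canonical class [CL]. They are simply connected, with $K_B^2=1$, $p_g=0$ and $c_2=11$. Since $K_B$ is characteristic,
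$$H^2(B;\mathbb Z)=\mathbb ZK_B\oplus E_8(-1).$$
Take $w=K_B$, so that $m=2$ and $\kappa=1$.

Let $Y$ be the blow-up of $\mathbb P^2$ at 30 of the 36 base points of a general pencil of sextics. Put $L=6H-E_Y$, so $L^2=6$. After blowing up the remaining base points, $L$ pulls back to the fibre class plus six sections. All fibres are irreducible, so $L$ is ample by Nakai's criterion.

The preimage in $\mathbb Z^8$ of the extended Hamming code is a copy of $E_8(2)$. This gives a map $\alpha:E_8\to\mathbb Z^8$ that doubles norms. Let $\tau$ be an isometry of $E_8$ with $1+\tau+\tau^2=0$, for example the tenth power of a Coxeter element. The map
$$v\longmapsto(\alpha v,\ \alpha\tau v,\ \alpha\tau^2v)\in\mathbb Z^{24}$$
multiplies norms by 6, and every vector in its image has coordinate sum zero.

Use these coordinates as coefficients of 24 of the exceptional curves of $Y$. The resulting classes are orthogonal to $L$. Sending also $K_B\mapsto L$, we obtain a homomorphism $H^2(B;\mathbb Z)\to H^2(Y;\mathbb Z)$ that multiplies the intersection form by 6.

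This homomorphism is induced by a map $f:Y\to B$ of degree 6. Indeed, each manifold is homotopy equivalent to a wedge of 2-spheres with a 4-cell attached according to its intersection form. The induced map of wedges sends the attaching class of $Y$ to six times that of $B$, and so extends.

Finally,
$$
\begin{aligned}
c_2(f^*TB-TY)&=6c_2(B)+L\cdot c_1(Y)+c_1(Y)^2-c_2(Y)\\
&=66-12-21-33=0 .
\end{aligned}
$$
Theorem 5.1 therefore applies for every $r\ge2$. This proves (1), and (2) follows from Lemma 2.1.

For the product structure built from $J_B$, every stable map to $X$ or $X\times\mathbb P^1$ lies over a single point of $B$. All invariants of these manifolds with two point insertions therefore vanish. ∎

### Proof of Theorem B

Let $M$ have fundamental group $G$ and universal cover $\widetilde M$. Trees of spheres are simply connected, so two-point evaluation lifts to the connected cover $(\widetilde M\times\widetilde M)/G$ of $M\times M$. If $G$ is infinite, this cover is noncompact and $\mathrm{pt}\times\mathrm{pt}$ pulls back to zero on it. So $M$ is not SRC.

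Now let $G$ be finite. The Godeaux–Serre construction [Ser] gives a smooth complete intersection threefold $B'$, of arbitrarily large multidegree, with a free linear action of $G$. Its hyperplane class descends to an ample class $w$ on $B=B'/G$. We have $\pi_1(B)=G$, and we can arrange $c_1(B)=-\kappa w$ with $\kappa\ge2$.

Write $b_3(B')=2g$. Let $Y$ be the blow-up of $\mathbb P^3$ along a smooth curve of genus $g$, and take $t$ large. By Wall's splitting theorem [Wa],
$$Y=Y_0\#g(S^3\times S^3),\qquad B'=B_0\#g(S^3\times S^3),$$
where $B_0$ is simply connected and has the rational cohomology ring of $\mathbb P^3$. Hence $B_0$ has the rational homotopy type of $\mathbb P^3$.

Between formal simply connected finite complexes of the same rational homotopy type, there are actual maps in both directions that are rational equivalences [Ma, Theorem B]. Choose one from $\mathbb P^3$ to $B_0$. After composing with complex conjugation if necessary, it pulls the hyperplane class back to $\nu H$ with $\nu>0$. Compose it with a map $Y_0\to\mathbb P^3$ classifying $L$. This gives a map $Y_0\to B_0$ of some degree $\delta$.

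We may assume it preserves the complements of the top cells. It then sends the attaching class of $Y_0$ to $\delta$ times that of $B_0$. Taking the connected sum adds $2g$ three-spheres $a_i,b_i$ to these complements, and adds $\sum[a_i,b_i]$ to each attaching class. Send $a_i\mapsto\delta a_i$ and $b_i\mapsto b_i$. The map then extends to $Y\to B'$.

The composite $f:Y\to B$ satisfies $f^*w=\nu L$. Apply Theorem 5.1 with $r=4$ and Lemma 2.1. Blowing up does not change the fundamental group. ∎

## 7. Proof of Theorem C

A projective SRC manifold is rationally chain connected, hence rationally connected. Rational connectedness is a stable birational invariant [Ko1, IV.3]. This proves one implication.

For the other, let $B$ be rationally connected of dimension $m$. We may assume $m\ge2$. We construct a stably birational model with $\mathrm{pt}^{*3}\ne0$, which suffices by Lemma 2.1.

**Step 1: the centre.** Three general points of $B$ lie on a rational curve [Ko1, IV.3.9]. Take a projective family of 1-cycles realizing this, and cut its base by general hyperplanes to a variety $\Delta$ of dimension $3m-3$. Resolve the total space to obtain a smooth projective variety $Z$ with morphisms
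$$\rho:Z\to\Delta,\qquad f:Z\to B .$$
Over a dense open set $\Delta^\circ$, the map $\rho$ is smooth with fibres $\mathbb P^1$. The triple fibre product over $\Delta^\circ$ maps dominantly and generically finitely to $B^3$. The cycles over $\Delta\setminus\Delta^\circ$ contain only a $(3m-1)$-dimensional set of triples of points.

Choose general $b_1,b_2,b_3\in B$. Put $Z_i=f^{-1}(b_i)$, which is smooth of dimension $d=2m-2$. Let $U_i$ be the preimage of a small closed ball around $b_i$. The $U_i$ are disjoint and retract onto the $Z_i$. Every fibre of $\rho$ meeting all three lies over $\Delta^\circ$.

Let $A$ be twice an ample class on $B$. Choose a very ample class $h$ on $Z$, and let $w_0$ be the degree of $h+f^*A$ on a general fibre of $\rho$. After adding to $h$ a large ample class from $\Delta$, every curve not contracted by $\rho$ has $h$-degree greater than $w_0$.

Embed $Z$ in $B\times\mathbb P^N$ by $f$ and $h$, and put $w=A+h$. Note that $N>d$. We have arranged:

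> $(\ast)$ A connected curve in $Z$ of degree at most $w_0$ that meets $U_1,U_2,U_3$ is a smooth fibre of $\rho$, of degree $w_0$.

The interpolating maps for $(Z_1,Z_2,Z_3;w_0)$ therefore correspond to the points of the triple fibre product over $(b_1,b_2,b_3)$. By generic smoothness, they satisfy the hypotheses of Proposition 4.1.

**Step 2: the ambient variety.** Fix $R>d$ and put $n=m+N+R$. Choose an integer $a_0$ so large that
$$\kappa=(R+1)a_0-(N+R+1)$$
exceeds $n$, and $\kappa w+c_1(B\times\mathbb P^N)$ is the class of an ample line bundle $\mathcal A$. Let
$$X=\mathbb P(\mathcal A^{-1}\oplus\mathcal O^R)\longrightarrow B\times\mathbb P^N$$
be the bundle of lines. Embed $Z$ using the section given by the last summand, and put $D=\mathbb P(\mathcal A^{-1}\oplus\mathcal O^{R-1})$.

The divisor $D$ is nef, the class $w+\frac12D$ is ample, and $c_1(X)=(R+1)D-\kappa w$. So (H1) and (H2) hold for the integrable structure $J_0$. The codimension $r=N+R-d$ satisfies $r-1>d$. The blow-up $M$ of $X$ along $Z$ is projective and birational to $B\times\mathbb P^{N+R}$.

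A curve in $X$ with $(a,w)=(a_0,1)$ has $A$-degree zero. It therefore lies in a fibre $X_b$ of $X\to B$, over a line in $\mathbb P^N$. In this class,
$$\langle\mathrm{pt},\mathrm{pt}\rangle^{X_b}=1. \tag{3}$$
Indeed, the two points determine the line. On that line, $\mathcal A^{-1}\oplus\mathcal O^R$ deforms to $\mathcal O(-a_0)\oplus\mathcal O(1-a_0)^R$. The projectivization of the latter is the blow-up of $\mathbb P^{R+1}$ along a linear space of codimension two, and our class is that of a general line.

**Step 3: legs.** Choose $x_i\in X_{b_i}$ not lying over $Z\subset B\times\mathbb P^N$. Fix an upper bound for $w$, at least $w_0+1$, and consider stable maps within this bound with $a\le a_0$.

Let $J$ be $C^\infty$-close to $J_0$, have the same jet along $Z$, and be generic off $Z$. In this step $D$ need not remain holomorphic. By Gromov compactness, all components still have nonnegative degree against $D$, $h$ and $A$. Since $\kappa>n$, there are no spheres with $a=0$ outside $E$.

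Consider a connected union of simple spheres outside $E$ that contains $x_i$ and meets $E$. It has $e\ge1$. It also has $w\ge1$: otherwise it would be close to the fibre of $X\to B\times\mathbb P^N$ through $x_i$, which misses $Z$. Lemma 3.1(b) gives
$$(R+1)(a_0-a)+\kappa(w-1)+(r-1)(e-1)\le d .$$
Each of $R+1$, $\kappa$ and $r-1$ exceeds $d$. Hence $(a,w,e)=(a_0,1,1)$.

Call such a union a *leg*. It has $A$-degree zero, so it is close to $X_{b_i}$. Its single point of intersection with $E$ therefore lies over $U_i$. Every sphere outside $E$ has $a\ge1$. So a stable map through $x_i$ that meets $E$ is a leg with a possibly empty curve in $E$ attached.

The bound on $w$ was arbitrary. It follows that
$$\mathrm{pt}*E=S^{a_0}T\xi+O(S^{a_0+1}),$$
where $\xi$ is a power series in $T$. Put $\eta=\xi\circ E=\sum_{j\ge0}T^j\eta_j$. The coefficient of $S^{3a_0}$ in $(\mathrm{pt}*E*E)^{*3}$ is $T^3\eta^{\circ3}$, so it suffices to show that $\eta^{\circ3}\neq0$.

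By (G2), for each $i$ and each $j\le w_0$, the class $\eta_j$ is carried by $p^{-1}(K_{i,j})$. Here $K_{i,j}\subset Z$ consists of $U_i$ and the points joined to it by a connected union of rational curves of degree at most $j$.

Expand the coefficient of $T^{w_0}$ in $\eta^{\circ3}$, using $U_i$ for the $i$-th factor. A nonzero term yields a connected curve meeting all three $U_i$. It consists of one piece for each factor and one piece for the product, with total degree at most $w_0$. By $(\ast)$, one piece is a whole fibre of $\rho$ and the other three are points. The fibre must be the piece belonging to the product, since otherwise two of the $U_i$ would meet. Hence:
$$\eta^{\circ3}\text{ and }\eta_0^{\circ3}\text{ have the same coefficient of }T^{w_0}. \tag{4}$$

**Step 4: the leading term.** Let $c$ be the class swept out by the legs, defined by $\langle\mathrm{pt},\,\cdot\,\rangle$ in degree $(a_0,1,1)$. It has dimension $d+1$.

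The coefficient of $q^{j-1}$ in $\eta_0$ has dimension $d+j(r-1)$, where $j\ge0$. It is carried by $p^{-1}U_i\simeq p^{-1}Z_i$, which has dimension $d+r-1$. So only $j=0,1$ occur. Classes with $e=0$ do not contribute to $\xi$, by the divisor axiom. Lemma 3.2 now gives
$$q\,\eta_0=\iota_*\big(\iota^*c-q\,p^*p_*\iota^*c\big).$$

The class $\iota^*c$ has dimension $d$ and is carried by $p^{-1}U_i$. The components of $Z_i$ are homologous in $Z$, by monodromy. The projective bundle formula therefore gives
$$q\,\eta_0=\delta\,\Phi[Z_i]+\varepsilon_i \tag{5}$$
for a rational number $\delta$. Here $\varepsilon_i$ is carried by the preimage of a union of cycles in $Z_i$ of dimension less than $d$.

To find $\delta$, let $V\subset Z$ be a general linear section of codimension $d$. Then
$$\delta\,(h^d\cdot Z_i)=\langle\mathrm{pt},[p^{-1}V]\rangle^M_{(a_0,1,1)}.$$
For generic $J$, the legs meeting $p^{-1}V$ are irreducible, isolated and transverse. The inequality of Step 3, applied to proper transforms, shows that their images are all the stable maps in $X$ of degree $(a_0,1)$ through $x_i$ and $V$. By Lemma 3.3 and (3), the right-hand side equals
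$$\langle\mathrm{pt},[V]\rangle^X_{(a_0,1)}=V\cdot X_{b_i}=h^d\cdot Z_i .$$
So $\delta=1$.

Finally, the cycles underlying $\varepsilon_i$ can be moved inside $Z_i$ off the finitely many points $u(z_i)$, where $u$ is interpolating. So the $\varepsilon_i$ do not contribute in degree $w_0$. By (4) and (5), the coefficient of $T^{w_0}$ in $q^3\eta^{\circ3}$ equals that in $\Phi[Z_1]\circ\Phi[Z_2]\circ\Phi[Z_3]$. This is nonzero by Proposition 4.1. Therefore $\mathrm{pt}^{*3}\ne0$. ∎
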